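\documentclass[11pt, oneside]{amsart}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Ff}{\mathcal F}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\crn}{cr}

\begin{document}

\title{Knot localization in equilateral random polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that most prime factors of an equilateral random $n$--gon are tight: uniformly in $n$, all but a fraction $O(m^{-\delta})$ of them are tied in isolated arcs with at most $m$ edges.
We also give power-law bounds from both sides for the number of factors of a given complexity, and we show that the largest factor has crossing number between $n^{1/2-o(1)}$ and $n^{1-\varepsilon}$.
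\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In this paper we prove, for equilateral random polygons, the form of the knot localization conjecture which says that most prime factors of a long random ring are tight.
The \emph{equilateral random polygon} $P_n$ is a walk of $n$ independent, uniformly distributed unit steps in $\R^3$, conditioned to close up; it is almost surely a knot.
We call an arc $J$ of a polygon \emph{isolated} if its convex hull meets the polygon only in $J$.
Such an arc carries a well-defined knot $\kappa(J)$, which is a summand of the polygon (Section~\ref{sec:anatomy}).
Throughout, $n$ is large, prime factors are counted with multiplicity, and $c$ and $C$ are positive constants that may change from line to line.

\begin{theorem}
\label{thm:local}
There is a constant $\delta>0$ with the following property.
For every $1\leq m\leq n$, the polygon $P_n$ has edge-disjoint isolated arcs $J_1,\ldots,J_q$, each with at most $m$ edges, such that
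$$P_n\cong Q\,\#\,\kappa(J_1)\,\#\cdots\#\,\kappa(J_q),$$
where $Q$ is obtained by replacing each $J_i$ with its chord, and the expected number of edges of $Q$ is at most $Cnm^{-\delta}$.
The expected number of prime factors is at most $Cnm^{-\delta}$ for $Q$, and at least $cn$ for $P_n$.
\end{theorem}

Complicated factors are therefore rare, but they are only polynomially rare.
Let $N_k$ be the number of prime factors of $P_n$ with bridge number at least $k$.

\begin{theorem}
\label{thm:power}
For $2\leq k\leq c\sqrt n$, we have
$$c\,n\,k^{-2}\leq \E N_k\leq C\,n\,k^{-1-\delta}.$$
The upper bound holds for every $k\geq 2$.
\end{theorem}

Our last result says that $P_n$ has very large prime factors but no giant one.
Let $b_{\max}$ and $\crn_{\max}$ be the largest bridge number and the largest crossing number of a prime factor of $P_n$.

\begin{theorem}
\label{thm:largest}
There is a constant $\varepsilon>0$ such that, for any $\omega(n)\to\infty$, with probability tending to one,
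$$\sqrt n/\omega(n)\leq b_{\max}\leq \crn_{\max}\leq n^{1-\varepsilon}.$$
\end{theorem}

The upper bounds come from planes that locally separate the past of the walk from its future.
At every scale, there is a definite chance that two such planes cut out an isolated arc around a given vertex (Proposition~\ref{prop:cover}).
The lower bounds come from a six-crossing alternating tangle that can form where two distant parts of the polygon meet.
Interlaced copies of this tangle are forced into a single prime factor, whatever the rest of the polygon does (Proposition~\ref{prop:rivets}).

\begin{remark}
Localization is also conjectured for self-avoiding polygons, and for polygons conditioned to have a fixed knot type.
We do not prove either of those statements.
Nor do we determine the exact exponents in the theorems above.
\end{remark}

\subsection{Historical notes}

That long random rings are knotted was proved on the lattice by Sumners and Whittington~\cite{SW} and Pippenger~\cite{Pip}, for Gaussian polygons by Diao, Pippenger, and Sumners~\cite{DPS}, and for equilateral polygons by Diao~\cite{Diao}; Even-Zohar~\cite{EZ} surveys the subject.
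These proofs exhibit some tight factors and give no control over the others.
Jungreis~\cite{Jun} and Diao, Nardo, and Sun~\cite{DNS} showed that knotting also occurs on a large scale.
We know of no earlier proof that most factors are tight, that some prime factor has polynomially large complexity, or that there is no giant factor.

The evidence for localization has mostly been numerical~\cite{Kat,Mar}.
Localization is assumed in the usual explanation of knot probabilities for equilateral polygons~\cite{Xio}.
The formulation in terms of most prime factors appears in the work of Cantarella, Deguchi, Schumacher, Shonkwiler, and Uehara~\cite{Can}, who tested it on very long self-avoiding polygons.
Beaton et al.~\cite{Bea} proved localization for lattice polygons of fixed knot type in a narrow tube.

To our knowledge, the existence of separating planes for spatial Brownian motion is an observation of Pemantle; compare Bass and Burdzy~\cite{BB}, who showed that planar Brownian motion has no separating lines.
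We prove the random walk version that we need.
The construction of prime knots from prime tangles follows Lickorish~\cite{Lic}, and the idea of a tangle that forces a coloring of every knot containing it goes back to Krebes~\cite{Kre}.

\section{Polygon anatomy}
\label{sec:anatomy}

A \emph{polygon} is an embedded, closed, piecewise linear curve in $\R^3\subset S^3$.
An \emph{arc} $J$ of a polygon is a connected, proper union of edges; $|J|$ is its number of edges, and its \emph{chord} is the segment joining its ends.
We write $B(x,r)$ for the closed ball of radius $r$ about $x$.

By Schubert's theorems~\cite{Sch1,Sch2}, a knot factors uniquely into primes, and $b-1$ is additive under connected sum, where $b$ is the bridge number.
A polygon with $N$ edges has $b\leq N/2$, hence at most $N/2$ prime factors, and it has crossing number at most $N^2$.

\subsection{Isolated arcs}

Let $J$ be an isolated arc of a polygon $P$.
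Choose a ray from each end of $J$ that meets $\conv(J)$ only in its initial point.
Such rays exist, since we may prolong the adjacent edges of $P$.
After perturbing the rays, follow both of them far out and join them by a segment.
We let $\kappa(J)$ be the knot type of the resulting polygon, which has $|J|+3$ edges.

The distance to $\conv(J)$ increases strictly along each ray, so the closing path is unknotted outside a small convex neighborhood of $\conv(J)$.
The permitted directions at an end of $J$ form a connected set.
Thus, $\kappa(J)$ depends only on $J$.

\begin{lemma}
\label{lem:isolated}
If $J$ is an isolated arc of $P$, and $P'$ is obtained by replacing $J$ with its chord, then $P'$ is a polygon and $P\cong P'\#\kappa(J)$.
\end{lemma}

\begin{proof}
The chord lies in $\conv(J)$, so $P'$ is embedded.
A small convex neighborhood of $\conv(J)$ meets $P$ in a single arc, with knot $\kappa(J)$.
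It meets $P'$ in an arc that closes to a quadrilateral, hence is unknotted.
The two polygons agree outside this ball.
\end{proof}

\subsection{Shielded arcs}

The hulls of different isolated arcs may overlap, so we need a stronger notion in order to remove many arcs at once.
Let $A$ be an arc of $P$ with ends $z^-$ and $z^+$.
We say that $A$ is \emph{shielded}, with \emph{radius} $R\geq 1$, if $P$ is a union of four consecutive arcs $A^-,A,A^+,A^\infty$, with $z^\pm\in A^\pm$, and there are a point $o$ and unit vectors $u^\pm$ such that
\begin{enumerate}
\item[(S1)] $u^\pm\cdot(x-z^\pm)<0$ for all $x\in A\setminus\{z^\pm\}$;
\item[(S2)] $u^\pm\cdot(x-z^\pm)>0$ for all $x\in A^\pm\setminus\{z^\pm\}$; and
\item[(S3)] $A\subset B(o,R)$, while $A^\infty$ is disjoint from $B(o,4R)$.
\end{enumerate}

\begin{lemma}
\label{lem:shield}
Let $A$ be shielded with radius $R$, and let $A'$ be an arc of diameter at most $2R$ that shares no edge with $A$.
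Then $\conv(A)$ and $\conv(A')$ meet only in common ends of $A$ and $A'$.
In particular, $A$ is isolated.
\end{lemma}

\begin{proof}
If $A'$ meets $A^\infty$, then $\conv(A')$ misses $B(o,R)$, by (S3).
Otherwise, $A'$ lies in $A^+$ or in $A^-$, and the claim follows from (S1) and (S2).
For the last statement, let $A'$ range over single edges.
\end{proof}

A family of arcs is \emph{minimal} if no member is contained in the union of the others.
Every family has a minimal subfamily with the same union.
In a minimal family, each edge lies in at most two arcs, since among three arcs through one edge, some two cover the third.

\begin{lemma}
\label{lem:decompose}
Let $A_1,\ldots,A_q$ be a minimal family of shielded arcs of $P$.
Then there are edge-disjoint isolated arcs $J_i\subset A_i$, with the same union as the $A_i$, such that
$$P\cong Q\,\#\,\kappa(J_1)\,\#\cdots\#\,\kappa(J_q),$$
where $Q$ is obtained by replacing each $J_i$ with its chord.
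\end{lemma}

\begin{proof}
Order the arcs by non-increasing radius, and let $J_i$ consist of the edges of $A_i$ that lie in no earlier arc.
By minimality, $J_i$ is non-empty and connected.
For $h<i$, Lemma~\ref{lem:shield} shows that $\conv(J_i)$ meets $\conv(A_h)$ only in ends of $J_i$.
Since $\conv(J_i)\cap P\subset A_i$, it follows that $J_i$ is isolated.
It also follows that the hulls of the $J_i$ meet only in common ends.
So each $J_i$ remains isolated when others are replaced with their chords, and we can apply Lemma~\ref{lem:isolated} repeatedly.
\end{proof}

\subsection{Rivets}

Place two vertical columns of three half-twists, with the same handedness, side by side.
Join their two inner ends at the top, and likewise at the bottom.
The result is the Montesinos tangle $\tau=\frac13+\frac13$, which consists of two arcs in a ball.
We need two of its properties.

First, $\tau$ is \emph{prime}: no ball inside it meets it in a single knotted arc, and no properly embedded disk separates its arcs.
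Indeed, a two-string tangle is prime if its double branched cover is irreducible and boundary-irreducible~\cite{Lic}, and the cover of $\tau$ is Seifert fibered over the disk with two exceptional fibers.

Second, $\tau$ has a non-zero Fox $3$--coloring that vanishes at all four ends.
Three half-twists return any pair of colors in $\Z/3$ to itself, so we can color the tops of the columns $(0,1)$ and $(1,0)$.

A \emph{rivet} in a knot $K$ is a ball $B$ such that $(B,B\cap K)$ is homeomorphic to $\tau$.
Two disjoint rivets are \emph{interlaced} if their arcs alternate along $K$.
This relation defines a graph on any family of disjoint rivets.

\begin{proposition}
\label{prop:rivets}
If $K$ has $q\geq 2$ disjoint rivets whose interlacement graph is connected, then $K$ has a prime factor with bridge number at least $q+1$.
\end{proposition}

\begin{proof}
Let $B_1,\ldots,B_q$ be the rivets, let $\Sigma$ be the union of their boundaries, and let $X$ be the closure of their complement in $S^3$.
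Whenever a ball in the interior of $X$ meets the knot in a single knotted arc, replace that arc with an unknotted one.
Each replacement removes a non-trivial summand, so the process ends with a summand $K'$ of $K$ having the same rivets and the same graph.
We will show that $K'$ is the desired factor.

Suppose a sphere in the interior of $X$ meets $K'$ in two points.
Rivets on opposite sides of it are not interlaced, so all the rivets lie on one side.
The other side is a ball in $X$, and its arc is unknotted.

Next, no disk in $X\setminus K'$ has boundary dividing the four punctures of some $\partial B_i$ into two pairs.
Such a disk would separate the two arcs of $K'$ outside $B_i$, whereas a rivet interlaced with $B_i$ meets both arcs and misses the disk.
There is no such disk inside $B_i$ either, because $\tau$ is prime.

Now suppose a sphere $F$ meets $K'$ in two points and has knotted arcs on both sides.
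Choose such an $F$, transverse to $\Sigma$, with as few intersection curves as possible.
By the above and the primeness of $\tau$, there is at least one curve.
So $F$ has two disjoint innermost disks, and one of them has at most one puncture.
Every sphere meets $K'$ an even number of times.
Together with the previous paragraph, this shows that the boundary of this disk also bounds a disk in $\Sigma$ with at most one puncture.
Within the latter, take an innermost disk $E$ of $\Sigma\setminus F$.

The disk $E$ cuts one of the balls bounded by $F$ into two balls.
If $E$ is unpunctured, one of them contains the whole knotted arc.
If $E$ is punctured, their knots sum to the original one.
In either case, one of the two contains a knotted arc.
The arc outside that ball is also knotted, since it has the knot on the far side of $F$ as a summand.
Pushing the boundary of the ball off $E$ contradicts the choice of $F$.
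Thus, $K'$ is prime or trivial.

Finally, take a diagram of $K'$ in which each rivet appears as the standard diagram of $\tau$ or its mirror.
The coloring of any one rivet extends by zero to a $3$--coloring of $K'$.
These $q$ colorings and the constant coloring $1$ are linearly independent.
A coloring is determined by its values on the bridges of a bridge presentation, so $b(K')\geq q+1$.
\end{proof}

\section{Random walks and cut planes}
\label{sec:walks}

We begin this section with some standard estimates, and we then use them to find shielded arcs.
Let $(S_i)_{i\in\Z}$ be the two-sided walk with independent, uniform unit steps and $S_0=0$.
Its \emph{arms} are $(S_i)_{i\geq0}$ and $(S_{-i})_{i\geq 0}$.
We also write $S_i$ for the vertices of $P_n$, with indices modulo $n$.
The law of $P_n$ is invariant under cyclic shifts of its edges.
For the local limit theorem and Sparre Andersen's theorem, see~\cite[Chapters XII and XV]{Fel}.

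\begin{enumerate}
\item[(W1)] For $k\geq3$, the density $f_k$ of $S_k$ is bounded.
By the local limit theorem, $f_k\leq Ck^{-3/2}$, and $f_k(x)\geq c_Lk^{-3/2}$ when $|x|\leq L\sqrt k$ and $k$ is large.
Likewise, the projection of $S_k$ to a plane lies in a given disk of radius $r\geq 1$ with probability at most $Cr^2/k$.

\item[(W2)] Any $k\leq 3n/4$ consecutive edges of $P_n$ have density $f_{n-k}(-x)/f_n(0)$ with respect to $k$ steps of the walk, where $x$ is their sum.
This density is at most $C$, and it is at least $c_L$ when $|x|\leq L\sqrt n$.

\item[(W3)] The function $\min(1,r/|x|)$ is superharmonic, so a walk started at $x$ visits $B(0,r)$ with probability at most $r/|x|$.
By (W1), $\E|S_k|^{-1}\leq Ck^{-1/2}$.
So, by (W2), some vertex $S_i$ of $P_n$ with $n/4\leq|i|\leq n/2$ lies in $B(0,r)$ with probability at most $Cr/\sqrt n$.
Also, $|S_i|^2-i$ is a martingale, so the mean exit time from $B(0,r)$ is at most $(r+1)^2$.

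\item[(W4)] For a unit vector $u$, the steps of $u\cdot S_i$ are uniform on $[-1,1]$.
Let $\sigma_x$ be the first $i\geq1$ with $u\cdot S_i\leq-x$.
By Sparre Andersen's theorem, $\PP(\sigma_0>k)$ is comparable to $(k+1)^{-1/2}$, and the gambler's ruin estimate gives $\PP(\sigma_x>k)\leq Cx/\sqrt k$ for $x\geq1$.
By optional stopping,
$$\E\big[|S_k|^2;\ \sigma_0>k\big]\leq\E[\min(\sigma_0,k)]\leq C\sqrt k.$$
\end{enumerate}

\subsection{Cut planes}

Fix a unit vector $e$, and let $U$ be the set of unit vectors within angle $\pi/6$ of $e$, with its area measure.

\begin{lemma}
\label{lem:wedge}
Let $u\in U$, let $x,k\geq1$, and put $\lambda=\sqrt k/x$.
Then
$$\int_U\PP\big(u\cdot S_i>-x\text{ and }v\cdot S_i>-x\text{ for all }0\leq i\leq k\big)\,dv\leq\frac{C}{\lambda\,(\log(2+\lambda))^{3/2}}.$$
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large.
Let $\theta\leq\pi/3$ be the angle between $u$ and $v$, and let $\theta_0=(\log\lambda)^{-3/4}$.
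By (W4), the directions with $\theta<\theta_0$ contribute at most $C\theta_0^2/\lambda$, as required.

Suppose $\theta\geq\theta_0$, and project the walk to the plane spanned by $u$ and $v$.
The projected steps are rotation-invariant and have length at most one.
The wedge
$$\Omega=\{z\,:\,u\cdot z\geq-x-1,\ v\cdot z\geq-x-1\}$$
has opening $\pi-\theta$, and its apex is within $3x$ of the origin.
Use polar coordinates $(\varrho,\phi)$ about the apex, with $\phi=0$ on the bisector, and let
$$H=\varrho^\nu\cos(\nu\phi),\qquad \nu=\frac{\pi}{\pi-\theta/2}\in\Big[1+\frac{\theta}{2\pi},\,2\Big].$$
On $\Omega$ we have $|\nu\phi|\leq\pi/2-\theta/4$, so $H\geq\theta\varrho^\nu/8$.

Stop the walk when one of the two inequalities in the statement first fails.
Until then, the unit disk about its position lies in the interior of $\Omega$, where $H$ is harmonic.
So the value of $H$ along the stopped walk is a non-negative martingale.
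The probability that the stopped walk reaches $\varrho\geq\sqrt k/\log\lambda$ is therefore at most
$$\frac8\theta\Big(\frac{3\log\lambda}{\lambda}\Big)^\nu\leq\frac{C(\log\lambda)^3}{\lambda}\exp\Big(-\frac{(\log\lambda)^{1/4}}{2\pi}\Big).$$
From any starting point, the mean exit time from a disk of radius $\sqrt k/\log\lambda$ is at most $Ck/(\log\lambda)^2$.
By the Markov property, the walk stays in that disk for $k$ steps with probability at most $C\exp(-c(\log\lambda)^2)$.
Both bounds are $O(\lambda^{-1}(\log\lambda)^{-3/2})$.
\end{proof}

We say that $S_0,\ldots,S_N$ has a \emph{cut} at time $t$ with \emph{normal} $u$ if $u\cdot S_i<u\cdot S_t<u\cdot S_j$ whenever $0\leq i<t<j\leq N$, and both $u\cdot(S_t-S_0)$ and $u\cdot(S_N-S_t)$ are at least $\sqrt N$.

\begin{proposition}
\label{prop:cut}
There is a constant $p>0$ such that, for all large $N$, the walk $S_0,\ldots,S_N$ has a cut with normal in $U$ with probability at least $p$.
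\end{proposition}

\begin{proof}
Let $\mathcal C(t,u)$ be the event of a cut at time $t$ with normal $u$, and let
$$Z=\sum_{N/2\leq t\leq 2N/3}\ \int_U\mathbf 1_{\mathcal C(t,u)}\,du.$$
Staying positive and ending above $\sqrt N$ are increasing events in the steps of a one-dimensional walk.
By the Harris inequality, (W4), and the central limit theorem, $c/N\leq\PP(\mathcal C(t,u))\leq C/N$.
Thus, $\E Z\geq c$.
Since $\PP(Z>0)\geq(\E Z)^2/\E Z^2$, it suffices to bound $\E Z^2$.
The terms with equal times contribute at most $C$.

Fix $s<t$ in the range of summation, and let $m=t-s\leq N/6$.
Consider five disjoint runs of steps:
\begin{enumerate}
\item the $m$ steps before $s$;
\item the $\lfloor m/2\rfloor$ steps after $s$;
\item the $\lfloor m/2\rfloor$ steps before $t$;
\item the $\lfloor N/3\rfloor$ steps after $t$; and
\item the $\lfloor N/3\rfloor$ steps before $s-m$.
\end{enumerate}
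Read runs (1), (3), and (5) in reverse order.
Let $X$ be one more than the sum of the lengths of the total displacements of runs (1)--(3).
On $\mathcal C(s,u)\cap\mathcal C(t,v)$, the partial sums of runs (1) and (2) have positive $u$--component, and those of runs (3) and (4) have positive $v$--component.
The partial sums of run (5) have both components greater than $-X$.

Let $y$ be the least of $1,2,4,\ldots$ with $X\leq y\sqrt m$.
By (W4) and Markov's inequality, the conditions on runs (1)--(3) hold together with a given value of $y$ with probability at most $Cy^{-2}m^{-3/2}$, uniformly in $u$ and $v$.
The condition on run (4) has probability at most $CN^{-1/2}$.
Applying Lemma~\ref{lem:wedge} to run (5), we obtain
\begin{align*}
\int_U\!\int_U\PP\big(\mathcal C(s,u)\cap\mathcal C(t,v)\big)\,du\,dv
&\leq\frac{C}{mN}\sum_{y=1,2,4,\ldots}\frac1y\Big(\log\Big(2+\frac{\sqrt{N/m}}{y}\Big)\Big)^{-3/2}\\
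&\leq\frac{C}{mN(\log(2+N/m))^{3/2}}.
\end{align*}
For the last inequality, split the sum at $y=(N/m)^{1/4}$.
There are at most $N$ choices of $s$, and $\sum_{m\leq N}m^{-1}(\log(2+N/m))^{-3/2}$ is bounded.
Hence, $\E Z^2\leq C$.
\end{proof}

\subsection{Good scales}
\label{sec:scales}

Choose $M$ so that, with probability at least $p/2$, the walk in Proposition~\ref{prop:cut} has such a cut and also stays in $B(0,M\sqrt N)$.
Put $D=2M+12$ and $\rho=D+M+3$, and fix an integer $h$ with $2^h>103\rho$.
Let $T_j^\pm$ be the times at which the two arms first leave $B(0,2^j)$, and let $\Ff_j$ be generated by the arms up to these times.

Let $j$ be large, and write $r=2^j$ and $N=r^2$.
Consider the three runs of $N$ steps that follow $T_j^+$ on the forward arm, and the following conditions:
\begin{enumerate}
\item[(a)] for each $i$, the $i^\text{th}$ partial sum of the first run is within $r/3$ of $(i/N)Dre$;
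\item[(b)] the second run has a cut with normal in $U$ and stays within $Mr$ of its start;
\item[(c)] for each $i$, the $i^\text{th}$ partial sum of the third run is within $r/3$ of $(i/N)101\rho re$; and
\item[(d)] no later vertex of the arm lies in $B(0,5\rho r)$.
\end{enumerate}
We call the scale $j$ \emph{good} if these conditions hold on the forward arm and also, with $-e$ and $-U$ in place of $e$ and $U$, on the backward arm.
We call $j$ \emph{good for $P_n$} if both arms of $P_n$ complete (a)--(c) within $n/4$ steps and no remaining vertex of $P_n$ lies in $B(0,5\rho r)$.
When (a)--(c) hold, each third run ends before time $T^\pm_{j+h}$, at distance at least $99\rho r$ from the origin.

\begin{lemma}
\label{lem:good_shield}
If $j$ is good for $P_n$, then the arc $A$ through $S_0$ that joins the two cuts is shielded with radius $\rho r$, and $|A|\geq r^2$.
Moreover, the inequalities in {\rm(S1)} hold for all $x\in B(0,2r)$.
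\end{lemma}

\begin{proof}
Let $z^\pm$ and $u^\pm$ be the vertices and normals of the cuts, and let $A^\pm$ run from $z^\pm$ to the end of the third run.
Up to the end of its second run, each arm stays within $(M+3)r$ of the segment from $0$ to $\pm Dre$.
Together with the condition on the remaining vertices, this gives (S3) with $o=0$.

By symmetry, it suffices to check (S1) and (S2) for $z=z^+$ and $u=u^+$, and it suffices to check them at vertices.
Let $y$ be the start of the second run.
Then $u\cdot(z-y)\geq r$ and $|y-Dre|\leq 3r$, and we have $u\cdot e\geq\frac12$.
If $x$ lies in $B(0,2r)$ or on the backward part of $A$, then
$$u\cdot(y-x)\geq Dr/2-(M+6)r=0.$$
This case includes the forward arm up to time $T_j^+$.
If $x$ lies on the first run, then $u\cdot(y-x)\geq-2r/3$.
In either case, $u\cdot(z-x)>0$.
On the second run, the required inequalities are part of the definition of a cut.
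On the third run, $u\cdot(x-z)\geq r-r/3>0$.
\end{proof}

\begin{lemma}
\label{lem:good_prob}
There are constants $p_1,\gamma>0$ such that, for all large $j$ and all $J\geq j$,
$$\PP(j\text{ is good}\mid\Ff_j)\geq p_1\qquad\text{and}\qquad\PP(\text{no scale in }[j,J]\text{ is good}\mid\Ff_j)\leq2^{-\gamma(J-j)}.$$
\end{lemma}

\begin{proof}
Given $\Ff_j$, the arms continue as independent walks.
Conditions (a) and (c) have probability bounded below, by Donsker's theorem, and (b) has probability at least $p/2$.
Given these, (d) fails on each arm with probability at most $5/99$, by (W3).
This proves the first inequality.

If $j$ is good, let $\Delta=\infty$.
Otherwise, let $\Delta$ be the least $d\geq h$ such that either one of (a)--(c) fails or an arm violates (d) before its time $T^\pm_{j+d}$.
Then $\{\Delta=d\}\in\Ff_{j+d}$.
If $\Delta=d>h$, an arm returns to $B(0,5\rho r)$ after leaving $B(0,2^{d-1}r)$.
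By (W3), $\PP(\Delta=d\mid\Ff_j)\leq C2^{-d}$ for all $d\geq h$.
So, for a small constant $\gamma>0$,
$$\E\big[2^{\gamma\Delta};\ \Delta<\infty\mid\Ff_j\big]\leq1-p_1+C\sum_{d\geq h}(2^{\gamma d}-1)2^{-d}\leq1.$$
The second inequality is trivial when $j\geq J$, and we proceed by downward induction on $j$.
Conditioning on $\Ff_{j+d}$ on the event $\{\Delta=d\}$ bounds the probability in question by
$$\E\big[2^{-\gamma(J-j-\Delta)};\ \Delta<\infty\mid\Ff_j\big]\leq2^{-\gamma(J-j)}.\qedhere$$
\end{proof}

\begin{proposition}
\label{prop:cover}
There is a constant $\delta\in(0,\frac14]$ such that, for $1\leq m\leq n$, with probability at least $1-Cm^{-\delta}$ some scale $j$ with $m^{1/8}\leq2^j\leq m^{1/4}$ is good for $P_n$ and gives an arc with at most $m$ edges.
\end{proposition}

\begin{proof}
We may assume that $m$ is large.
Let $J$ be the largest scale in the range.
For the walk, some scale in the range is good except with probability $Cm^{-\gamma/8}$, by Lemma~\ref{lem:good_prob}.
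By (W3), both times $T^\pm_{J+h}$ are at most $m/4$ except with probability $Cm^{-1/2}$.

Outside these exceptions, there is a scale in the range at which both arms complete (a)--(c) within $m/4$ steps and satisfy (d) up to time $n/4$.
This event depends on at most $n/2$ consecutive steps.
By (W2), it fails for $P_n$ with probability at most $C(m^{-\gamma/8}+m^{-1/2})$.
By (W3), one of the other vertices of $P_n$ lies in $B(0,5\rho m^{1/4})$ with probability at most $Cm^{1/4}/\sqrt n\leq Cm^{-1/4}$.
\end{proof}

\section{Close encounters and rivets}
\label{sec:encounters}

We now show that a stretch of $\ell$ steps has a definite chance of containing about $\sqrt\ell$ interlaced rivets.

By approximating a large copy of $\tau$, choose two disjoint equilateral arcs $\alpha$ and $\beta$ that are transverse to the boundary of a ball $B(0,R_0)$, meet the ball in $\tau$, and leave it along four disjoint rays.
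Prolong them along these rays so that each has $w$ edges and all four ends are at distance at least $R_1$ from the origin.
The constant $R_1$ will be chosen below, with $R_0$ held fixed.
Denote their vertices by $\alpha_i$ and $\beta_i$.
Fix $\eta\in(0,1)$ such that moving each vertex by at most $2\eta$ does not change the tangle in the ball.

A pair of times $(s,t)$ with $t>s+2w$ is a \emph{candidate} if
\begin{enumerate}
\item[(i)] for $0\leq i\leq w$, the vector $S_{s+i}-S_s$ is within $\eta$ of $\alpha_i-\alpha_0$, and $S_{t+i}-S_t$ is within $\eta$ of $\beta_i-\beta_0$; and
\item[(ii)] $S_t-S_s$ is within $\eta$ of $\beta_0-\alpha_0$.
\end{enumerate}
Its \emph{windows} are $[s,s+w]$ and $[t,t+w]$, and its \emph{center} is $z=S_s-\alpha_0$.
A time $i$ outside the windows \emph{spoils} the candidate if $|S_i-z|\leq3R_0+1$.
If no time spoils it, then only the edges in the windows meet $B(z,3R_0)$, and $B(z,R_0)$ is a rivet.

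For $a=1,2,3,4$, let $I_a$ be the set of multiples of $w$ in $[2a\ell/11,(2a+1)\ell/11]$.
From now on, we consider only candidates in $I_1\times I_3$ and in $I_2\times I_4$.
Distinct unspoiled candidates give disjoint rivets.
Indeed, if two such rivets met, then the second would lie in the ball $B(z,3R_0)$ of the first, so the two would have the same windows.
Every rivet from $I_1\times I_3$ is interlaced with every rivet from $I_2\times I_4$.

Let $Y$ and $Y'$ count the candidates in $I_1\times I_3$ and in $I_2\times I_4$, respectively, that are not spoiled by any time in $[0,\ell]$.

\begin{proposition}
\label{prop:rich}
For a suitable $R_1$, there is a constant $c_0>0$ such that, for the walk and all large $\ell$,
$$\PP\big(Y\geq c_0\sqrt\ell\text{ and }Y'\geq c_0\sqrt\ell\big)\geq c_0.$$
\end{proposition}

\begin{proof}
We first show that $\E[YY']\geq c\ell$.
Fix $(s,s',t,t')\in I_1\times I_2\times I_3\times I_4$.
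Condition on the steps in the four windows, and assume that they satisfy (i) for both $(s,t)$ and $(s',t')$.
This has a positive probability that does not depend on $\ell$.
Let $G_1$, $G_2$, and $G_3$ be the sums of the steps in the three gaps between the windows.
Each gap has at least $\ell/12$ steps.
The two instances of (ii) say that $G_1+G_2$ and $G_2+G_3$ lie in prescribed balls of radius $\eta$, at bounded distance from the origin.
Restricting to $|G_2|\leq\sqrt\ell$ and applying (W1) to $G_1$ and $G_3$, we see that both hold with probability at least $c_1\eta^6\ell^{-3}$ once $\ell$ is large.
Here, $c_1$ is an absolute constant.

Suppose, in addition, that a time $i\in[0,\ell]$ spoils $(s,t)$.
Let $d$ be the number of steps between $i$ and the nearer window of $(s,t)$.
For large $R_1$, we have $d\geq R_1/2$, since steps have unit length.
The sum $G_0$ of these $d$ steps must lie in a prescribed ball of radius $3R_0+2$, and at least $d/2$ of them are unconditioned.
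If $i<t$, list the three constrained sums in the order
$$G_0,\qquad G_1+G_2,\qquad G_2+G_3.$$
If $i>t$, interchange the last two.
In either case, each of the last two sums contains at least $\ell/12$ unconditioned steps that occur in no earlier sum.
(When $s<i<t$, this is because $G_0$ uses at most half of the steps between the windows of $(s,t)$.)
Applying (W1) to the sums in reverse order, we find that all three constraints hold with probability at most $C_1\eta^6\ell^{-3}d^{-3/2}$, where $C_1$ depends only on $R_0$.

Each $d$ arises from at most four times $i$, and the same estimate holds for $(s',t')$ by reversing time.
Choose $R_1$ so that $8C_1\sum_{d\geq R_1/2}d^{-3/2}\leq c_1/2$.
Then both pairs are counted with probability at least $c\ell^{-3}$.
Summing over the quadruples gives $\E[YY']\geq c\ell$.

Next, we bound $\E Y^4$ by the usual moment calculation for intersections of walks; compare~\cite{Law}.
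Let $R_2=|\beta_0-\alpha_0|+1$.
Recenter the walk at a time between $I_1$ and $I_3$.
For $x\in\Z^3$, let $L(x)$ and $L'(x)$ count the visits of the two resulting arms to $B(x,R_2+1)$ within $\ell$ steps.
These arms are independent, and $Y\leq\sum_xL(x)L'(x)$.
Let
$$g(x)=\sum_{a=0}^\ell\PP\big(|S_a-x|\leq2R_2+2\big).$$
Ordering four visits by time gives
$$\E\big[L(x_1)\cdots L(x_4)\big]\leq\sum_\pi\prod_{a=1}^4g\big(x_{\pi(a)}-x_{\pi(a-1)}\big),$$
where $\pi$ ranges over the permutations of $\{1,2,3,4\}$ and $x_{\pi(0)}=0$.
By independence and the Cauchy--Schwarz inequality, $\E Y^4\leq24^2\big(\sum_xg(x)^2\big)^4$.
By (W1),
$$\sum_xg(x)^2\leq C\sum_{a,b=0}^\ell\PP\big(|S_{a+b}|\leq4R_2+4\big)\leq C\sqrt\ell.$$
Thus, $\E Y^4\leq C\ell^2$, and the same holds for $Y'$.

It follows that $\E[(YY')^2]\leq C\ell^2$.
By the Paley--Zygmund inequality, $YY'\geq c\ell$ with probability at least $c$.
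Each of $Y$ and $Y'$ exceeds $\Lambda\sqrt\ell$ with probability at most $C\Lambda^{-4}$, and taking $\Lambda$ to be a large constant completes the proof.
\end{proof}

We call the block $[0,\ell]$ \emph{rich} if the event in Proposition~\ref{prop:rich} occurs.
It remains to account for the rest of the polygon.

\begin{lemma}
\label{lem:outside}
If $\ell\leq n/4$ is large, then the expected number of candidates of $P_n$ that are spoiled by a time outside $[0,\ell]$ is at most $C$.
\end{lemma}

\begin{proof}
Represent the spoiling time $i$ within $n/2$ of $\ell/2$.
Then $S_s$, $S_t$, and $S_i$ are within bounded distance of one another, and this event involves at most $3n/4$ consecutive edges.
By (W1) and (W2), it has probability at most $C\ell^{-3/2}d^{-3/2}$, where $d\geq\ell/11$ is the distance from $i$ to $[s,t]$.
The sum over $i$ is at most $C\ell^{-2}$, and there are at most $\ell^2$ pairs $(s,t)$.
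\end{proof}

\section{Counting the factors}
\label{sec:counting}

We can now prove the results stated in the introduction, starting with the decomposition.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By increasing $C$, we may assume that $m$ is large.
Taking each vertex of $P_n$ in turn as $S_0$, collect all the shielded arcs described in Proposition~\ref{prop:cover}.
By that proposition, the expected number of edges lying in none of these arcs is at most $Cnm^{-\delta}$.

Pass to a minimal subfamily $A_1,\ldots,A_q$ with the same union.
Each $A_i$ has at least $m^{1/4}$ edges, by Lemma~\ref{lem:good_shield}, so $q\leq2nm^{-1/4}$.
Lemma~\ref{lem:decompose} gives the required decomposition.
The edges of $Q$ are the $q$ chords and the uncovered edges, so their expected number is at most $Cnm^{-\delta}$.
This also bounds the expected number of prime factors of $Q$.
The lower bound for $P_n$ is the case $k=2$ of the lower bound in Theorem~\ref{thm:power}, which is proved independently below.
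\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
For the upper bound, we may assume $4\leq k\leq n$.
Take the decomposition above with $m=k$.
Each $\kappa(J_i)$ has bridge number at most $(k+3)/2<k$, so every factor counted by $N_k$ comes from $Q$.
By additivity, $(k-1)N_k\leq b(Q)$, and $\E\,b(Q)\leq Cnk^{-\delta}$.

For the lower bound, let $\ell$ be the larger of $\lceil(k/c_0)^2\rceil$ and a large constant $\ell_0$.
By Proposition~\ref{prop:rich}, we can choose $r=2^j$ comparable to $\sqrt\ell$ so that, with probability at least $c_0/2$, the block $[0,\ell]$ of the walk is rich and stays in $B(0,r)$.
This event lies in $\Ff_j$.
By Lemma~\ref{lem:good_prob}, it occurs with $j$ good with probability at least $c_0p_1/2$.
For a large integer constant $L$, we lose at most half of this probability by also requiring
$$T^\pm_{j+h}\leq L\ell\qquad\text{and}\qquad\big|S_{\lfloor n/4\rfloor}-S_{-\lfloor n/4\rfloor}\big|\leq L\sqrt n.$$
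Since $k\leq c\sqrt n$, we may assume that $\ell/n$ is as small as we wish; in particular, $L\ell\leq n/4$.
Imposing (d) only up to time $n/4$, we obtain an event to which the lower bound in (W2) applies.
So this event has probability at least some constant $c_2>0$ for $P_n$.

By (W3), one of the other vertices of $P_n$ lies in $B(0,5\rho r)$ with probability at most $C\sqrt{\ell/n}$.
By Lemma~\ref{lem:outside}, more than $c_0\sqrt\ell/2$ candidates are spoiled from outside the block with probability at most $C/\sqrt\ell$.
Both bounds are less than $c_2/4$ when $\ell/n$ is small and $\ell_0$ is large.
Thus, with probability at least $c_2/2$, the scale $j$ is good for $P_n$, and the block contains at least $c_0\sqrt\ell\geq k$ disjoint rivets, including some of each kind.

On this event, let $A$ be the arc given by Lemma~\ref{lem:good_shield}.
It contains the block and extends at most $L\ell$ edges to either side of $S_0$.
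The rivets lie in $B(0,2r)$.
If we close $A$ using rays in directions near $u^\pm$, then the closing path misses this ball, by the same lemma.
So the rivets are rivets of $\kappa(A)$, and their interlacement graph is connected.
By Proposition~\ref{prop:rivets}, $\kappa(A)$ has a prime factor with bridge number at least $k$.

Finally, apply this argument at $\lfloor n/(2L\ell+1)\rfloor$ vertices spaced $2L\ell+1$ apart.
The resulting arcs are disjoint, so Lemma~\ref{lem:decompose} shows that the connected sum of their knots is a summand of $P_n$.
Hence, $\E N_k\geq cn/\ell\geq cnk^{-2}$.
\end{proof}

For the last proof, we need Lackenby's theorem~\cite{Lac} that
$$\crn(K_1)+\cdots+\crn(K_q)\leq152\,\crn(K_1\#\cdots\#K_q)$$
for all knots $K_1,\ldots,K_q$.

\begin{proof}[Proof of Theorem~\ref{thm:largest}]
The middle inequality holds because $b(K)\leq\crn(K)$ for every non-trivial knot $K$.

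For the lower bound, we may assume $\omega\leq\log n$.
Let $\ell=\lfloor n/\omega\rfloor$, and take $\lfloor n/(2\ell)\rfloor$ consecutive blocks of length $\ell$.
For the walk, these blocks are independent.
By Proposition~\ref{prop:rich} and (W2), one of the corresponding blocks of $P_n$ is rich with probability tending to one.
By Lemma~\ref{lem:outside}, the expected total number of candidates spoiled from outside their own blocks is $O(\omega)=o(\sqrt\ell)$.
So, with probability tending to one, some block has at least $c_0\sqrt\ell/2$ rivets of each kind.
Proposition~\ref{prop:rivets} then gives $b_{\max}\geq c_0\sqrt\ell\geq\sqrt n/\omega$.

For the upper bound, take the decomposition from the proof of Theorem~\ref{thm:local} with $m=\lfloor n^{1/4}\rfloor$.
Each $\kappa(J_i)$ has crossing number at most $(m+3)^2\leq C\sqrt n$.
By Lackenby's theorem, it remains to bound $\crn(Q)$.
We do so by counting the pairs of edges of $Q$ whose projections to a fixed plane meet.
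A small change of direction gives a regular projection without creating new pairs.

By (W1), a walk of at most $n$ steps makes at most $CR^2\log n$ expected visits, in projection, to a disk of radius $R\geq1$, wherever it starts.
By the strong Markov property, it makes more than $\frac12R^2(\log n)^3$ visits with probability at most $C\exp(-c(\log n)^2)$.
Apply this estimate and (W2) to the two arms at every vertex.
With probability tending to one, for every vertex of $P_n$ and every integer $1\leq R\leq n$, at most $R^2(\log n)^3$ vertices lie within distance $R$ of it in projection.
Assume this from now on.

Give each edge $f$ of $Q$ a size $r(f)$ and a support, as follows.
If $f$ is the chord of $J_i$, and $A_i$ comes from the scale $j$, then $r(f)=2^j$ and the support is the vertex set of $A_i$.
If $f$ is an uncovered edge, then $r(f)=1$ and the support consists of its ends.
In both cases, the support has at least $r(f)^2$ vertices, and its convex hull contains $f$ and has diameter at most $2\rho r(f)$.
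By minimality, each vertex lies in at most six supports.
It follows that $\sum_fr(f)^2\leq6n$, and that the number of edges of size $r$ meeting a given edge $f$ in projection is at most
$$C\,\frac{\max(r,r(f))^2}{r^2}\,(\log n)^3.$$

Sizes are powers of two, and chords have size at least $m^{1/8}$.
Charging each pair of chords to one of larger size, we find at most $Cnm^{-1/4}(\log n)^3$ such pairs.
Each uncovered edge belongs to at most $C(\log n)^4$ pairs.
By Markov's inequality, there are at most $nm^{-\delta/2}$ uncovered edges with probability tending to one.
Therefore,
$$\crn(Q)\leq Cn^{1-\delta/8}(\log n)^4,$$
and the theorem holds with $\varepsilon=\delta/9$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} R. F. Bass and K. Burdzy, \emph{Cutting Brownian paths}, Mem. Amer. Math. Soc. \textbf{137} (1999), no.~657.

\bibitem{Bea} N. R. Beaton, K. Ishihara, M. Atapour, J. W. Eng, M. Vazquez, K. Shimokawa, and C. E. Soteros, \emph{A first proof of knot localization for polymers in a nanochannel}, J. Phys. A \textbf{57} (2024).

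\bibitem{Can} J. Cantarella, T. Deguchi, H. Schumacher, C. Shonkwiler, and E. Uehara, \emph{Random knotting in very long off-lattice self-avoiding polygons}, arXiv:2601.04102.

\bibitem{Diao} Y. Diao, \emph{The knotting of equilateral polygons in $\R^3$}, J. Knot Theory Ramifications \textbf{4} (1995), 189--196.

\bibitem{DNS} Y. Diao, J. C. Nardo, and Y. Sun, \emph{Global knotting in equilateral random polygons}, J. Knot Theory Ramifications \textbf{10} (2001), 597--607.

\bibitem{DPS} Y. Diao, N. Pippenger, and D. W. Sumners, \emph{On random knots}, J. Knot Theory Ramifications \textbf{3} (1994), 419--429.

\bibitem{EZ} C. Even-Zohar, \emph{Models of random knots}, J. Appl. Comput. Topol. \textbf{1} (2017), 263--296.

\bibitem{Fel} W. Feller, \emph{An introduction to probability theory and its applications, Vol.~II}, 2nd ed., Wiley, 1971.

\bibitem{Jun} D. Jungreis, \emph{Gaussian random polygons are globally knotted}, J. Knot Theory Ramifications \textbf{3} (1994), 455--464.

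\bibitem{Kat} V. Katritch, W. K. Olson, A. Vologodskii, J. Dubochet, and A. Stasiak, \emph{Tightness of random knotting}, Phys. Rev. E \textbf{61} (2000), 5545--5549.

\bibitem{Kre} D. A. Krebes, \emph{An obstruction to embedding 4-tangles in links}, J. Knot Theory Ramifications \textbf{8} (1999), 321--352.

\bibitem{Lac} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. \textbf{2} (2009), 747--768.

\bibitem{Law} G. F. Lawler, \emph{Intersections of random walks}, Birkh\"auser, 1991.

\bibitem{Lic} W. B. R. Lickorish, \emph{Prime knots and tangles}, Trans. Amer. Math. Soc. \textbf{267} (1981), 321--332.

\bibitem{Mar} B. Marcone, E. Orlandini, A. L. Stella, and F. Zonta, \emph{Size of knots in ring polymers}, Phys. Rev. E \textbf{75} (2007), 041105.

\bibitem{Pip} N. Pippenger, \emph{Knots in random walks}, Discrete Appl. Math. \textbf{25} (1989), 273--278.

\bibitem{Sch1} H. Schubert, \emph{Die eindeutige Zerlegbarkeit eines Knotens in Primknoten}, S.-B. Heidelberger Akad. Wiss. Math.-Nat. Kl. (1949), 57--104.

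\bibitem{Sch2} H. Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61} (1954), 245--288.

\bibitem{SW} D. W. Sumners and S. G. Whittington, \emph{Knots in self-avoiding walks}, J. Phys. A \textbf{21} (1988), 1689--1694.

\bibitem{Xio} A. Xiong, A. J. Taylor, M. R. Dennis, and S. G. Whittington, \emph{Knot probabilities in equilateral random polygons}, J. Phys. A \textbf{54} (2021), 405001.

\end{thebibliography}

\end{document}
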